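# Rationalification holds in dimension three and fails in all higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár conjectured that every variety admits a proper birational modification with rational singularities that is an isomorphism wherever the singularities are already rational. We settle the conjecture over ℂ. It is true in dimension at most three and false in every dimension at least four. In the counterexamples, a variety with rational singularities does not even have a Du Bois compactification.

## 1. Introduction

Varieties are integral, separated and defined over ℂ. The basic question of partial resolution is this: for which classes of singularities can every variety be modified to have only singularities in the class, without changing the points already in it?

The principal known positive answers are the following.

- **Simple normal crossings** are due to Szabó [Sz] and Bierstone–Milman [BM]. **Semi-simple normal crossings pairs** are due to Bierstone–Vera Pacheco [BV], answering a question of Kollár.
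- **Toroidal singularities** are due to Włodarczyk [W1].
- **Normal crossings**, allowing orbifolds, were settled in 2026 by Belotto da Silva–Bierstone, Włodarczyk and Abramovich–Temkin [BB, W2, AT]; see also [BBB].
- **Klt singularities** follow from the minimal model program [BCHM].
- **Cohen–Macaulay singularities** are due to Česnavičius [Če], building on Kawasaki [Ka].

Rational singularities lie between the last two classes. Let $U\subset X$ be a dense open subset with rational singularities. A *rationalification* is a proper birational morphism $X'\to X$ that is an isomorphism over $U$, where $X'$ has rational singularities. Kollár conjectured that one always exists. Berquist [Be] records the conjecture and notes that it is open even for a normal threefold with a single non-rational point on a curve of rational singularities. See also [DS, §3].

**Theorem A.** *For every $n\ge4$ there are a normal projective $n$-fold $\bar X$, smooth outside a smooth curve, and a finite set $\Phi\subset\bar X$ such that:*

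1. *$U=\bar X\setminus\Phi$ has rational singularities;*
2. *no proper variety containing $U$ as a dense open subset has Du Bois singularities.*

*In particular, $(\bar X,U)$ has no rationalification. For $n=3$ there is such an example with "Du Bois" in place of "rational" in (1).*

**Theorem B.** *If $\dim X\le3$, a rationalification exists for every dense open $U\subset X$ with rational singularities.*

The morphism in Theorem B is proper, as the conjecture asks. We do not claim that it is projective.

The examples in Theorem A are families of cones. The difficulty is that a modification need not respect the cone structure. We fibre an arbitrary modification in curves and use the first derivative along the rulings to detect nonzero cohomology.

For Theorem B we show that a one-parameter family of rational surface singularities has, after a finite base change, a Du Bois limit on a suitable blow-up. This rests on two applications of the Euclidean algorithm.

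Cones defined by ℚ-divisors go back to Pinkham and Demazure [Pi, De]. The proof of Lemma 3.2 uses Laufer's computation sequences [La], and minimal cycles in the spirit of Némethi [Né].

### Results used

We use resolution of singularities, including its snc-preserving form. Toroidal and klt singularities are rational, finite quotients of rational singularities are rational, and rational singularities are Du Bois; see [Ko]. We also use the following.

**(T1) Du Bois' exact triangle** ([DB]; [Ko, Ch. 6]). Let $\rho:T\to X$ be a proper morphism of reduced schemes that is an isomorphism outside a reduced closed subscheme $\Sigma\subset X$. Put $E=\rho^{-1}(\Sigma)_{\rm red}$. There is an exact triangle
$$\underline\Omega^0_X\to R\rho_*\underline\Omega^0_T\oplus\underline\Omega^0_\Sigma\to R\rho_*\underline\Omega^0_E\xrightarrow{+1}.$$
It has two consequences.

- (a) If $T,E,\Sigma$ are Du Bois and $R\rho_*I_E=I_\Sigma$, then $X$ is Du Bois.
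- (b) If $T,E,X$ are Du Bois, then $R\rho_*I_E\to R\rho_*\mathcal O_T$ factors through $\mathcal O_X$. It therefore vanishes on higher direct images.

**(T2) Equidimensional models** [AK, Theorem 2.1 and §4]. Let $P_0\to Y$ be a projective surjection with geometrically integral generic fibre. There are modifications $P\to P_0$ and $Y'\to Y$, with $P$ toroidal and $Y'$ smooth, such that the induced map $P\to Y'$ is an equidimensional morphism.

**(T3) Inversion of adjunction** [KS]. If a reduced Cartier divisor $H\subset X$ is Du Bois and $X\setminus H$ has rational singularities, then $X$ has rational singularities.

**(T4) Laufer's criterion** [La]. The exceptional curves $E_i$ of the minimal resolution of a rational surface singularity form a tree of smooth rational curves. The fundamental cycle is reached from $0$ by steps $Z\mapsto Z+E_i$ with $Z\cdot E_i\le1$.

**(T5) Klt modifications.** Every normal variety has a proper birational modification with rational singularities that is an isomorphism over its klt locus. Indeed, take a projective log resolution with reduced exceptional divisor $E$. The relative log canonical model for $K+(1-\epsilon)E$, with $0<\epsilon\ll1$, exists by [BCHM] and has these properties.

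## 2. Proof of Theorem A

### 2.1. The examples

Put $d=n-2\ge1$. We choose:

- a smooth projective curve $\bar C$, with a point $0$ and a local parameter $t$ at $0$;
- a smooth projective $(d+1)$-fold $\bar Y$, with a surjection $h:\bar Y\to\bar C$ having connected fibres;
- a line bundle $N$ on $\bar Y$.

We require three properties.

(i) All cohomology of $N$ on the generic fibre vanishes.

(ii) The restriction of $N$ to the double fibre $2h^*(0)$ is globally generated.

(iii) If $d\ge2$, then $H^i(\mathcal O)=0$ on the generic fibre for $i>0$.

*The case $d=2$.* Two general curves of bidegree $(2,3)$ on $\mathbb P^1\times\mathbb P^1$ meet transversally in twelve points. Write these as $\mathbf p\in(\mathbb A^2)^{12}$. Since $h^0(\mathcal O(2,3))=12$, evaluation of sections at twelve general points $\mathbf q$ is bijective.

Near $t=0$, blow up $\mathbb P^1\times\mathbb P^1\times\mathbb A^1$ along the twelve sections $\mathbf p+t^2(\mathbf q-\mathbf p)$. Let $N$ be $\mathcal O(2,3)$ twisted by minus the exceptional divisor. Extend these data to a smooth projective model over $\mathbb P^1$. Properties (i) and (iii) are clear. Modulo $t^2$ the family is constant, and the two original curves generate $N$. This gives (ii).

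*The case $d>2$.* Take the product of the preceding example with $\mathbb P^{d-2}$.

*The case $d=1$.* Take an elliptic curve $J$ and a finite map $\bar C\to\operatorname{Pic}^0J$ that is ramified at $0$ and sends $0$ to the origin. Let $\bar Y=J\times\bar C$, and let $N$ be the pullback of the Poincaré bundle.

In every case put $L=\omega_{\bar Y}\otimes N^{-1}$. By Serre duality, $L$ has no cohomology on the generic fibre. Choose a very ample $M$ such that $M\otimes L^{-2}$ is very ample and such that $M^a$ and $L\otimes M^a$ have no higher direct images under $h$ for $a\ge1$.

Choose a section $\beta$ of $M\otimes L^{-2}$ with smooth connected zero divisor $B$. The map $\beta:L^2\to M$ defines a graded algebra
$$\mathcal R=\bigoplus_{k\ge0}\mathcal R_k,\qquad \mathcal R_{2a}=M^a,\qquad\mathcal R_{2a+1}=L\otimes M^a.$$
Consider
$$\rho:T=\operatorname{Spec}_{\bar Y}\mathcal R\longrightarrow X=\operatorname{Spec}_{\bar C}h_*\mathcal R.$$
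Since $\mathcal R$ is finite over $\operatorname{Sym}M$, this morphism is proper. It contracts the zero section $\bar Y$ to a curve of vertices, which we identify with $\bar C$, and is an isomorphism elsewhere.

If $x,y$ are local generators of $L,M$, then $T$ has equation $x^2=\beta y$. Thus $T$ has transversal $A_1$ singularities along the copy of $B$ in the zero section, and is otherwise smooth. Hence $X$ is normal, and smooth outside $\bar C$. Choose a projective compactification $\bar X$ that is smooth outside $\bar C$.

We have $R^i\rho_*\mathcal O_T=\bigoplus_kR^ih_*\mathcal R_k$. For $d\ge2$ and $i>0$ this sheaf has finite support. So $\bar X$ has rational singularities outside a finite set $\Phi\subset\bar C$. For $d=1$, the same computation in degrees $k>0$ and (T1a) show that $\bar X$ is Du Bois outside a finite set $\Phi\subset\bar C$. In both cases we include $0$ in $\Phi$ and put $U=\bar X\setminus\Phi$.

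### 2.2. An obstruction on every modification

Let $f:X'\to\bar X$ be proper, birational and an isomorphism over $U$. The closure $C'$ of $\bar C\setminus\Phi$ in $X'$ maps isomorphically to $\bar C$.

Choose an affine neighbourhood $V\subset f^{-1}(X)$ of the point of $C'$ over $0$. After shrinking, $V$ lies over an affine neighbourhood $C$ of $0$ and contains the whole part of $C'$ over $C$. We may assume that $C\cap\Phi=\{0\}$, and that $t$ is regular on $C$ and vanishes only at $0$.

Put $Y=h^{-1}(C)$. Let $W_V\to V$ be a resolution such that $W_V\to Y$ is a morphism.

**Proposition 2.1.** *The element $t$ does not annihilate the cokernel of*
$$H^d(Y,\mathcal O)\longrightarrow H^d(W_V,\mathcal O).$$

*Proof.* Shrinking $C$ localizes this cokernel, so we are free to do so.

**Step 1: fibre the modification in curves.** Let $F=\mathbb C(Y)$. The function field of $X$ is $F(x)$, where $x$ is a nonzero rational section of $L$. Apply (T2) to a model of this field that is projective over $Y$ and maps to $X'$. We obtain proper morphisms
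$$P\xrightarrow{\,p\,}Y'\xrightarrow{\,\mu\,}Y$$
and a morphism $P\to X'$. Here $\mu$ is birational, $Y'$ is smooth, $P$ has rational singularities, and the fibres of $p$ are curves.

Let $P_V$ be the preimage of $V$. It is proper and birational over $V$, so $H^d(P_V,\mathcal O)=H^d(W_V,\mathcal O)$.

Since $P$ is birational to $\mathbb P^1\times Y'$ over $Y'$, we have $R^1p_*\mathcal O_P=0$. Also $R^2p_*$ vanishes on coherent sheaves. Therefore $H^1(\mathcal O_Z)=0$ for every closed subscheme $Z$ supported in a fibre of $p$.

The morphism $g:P_V\to V\times Y'$ is proper, and its fibres are closed subsets of fibres of $p$. The theorem on formal functions gives $R^ig_*\mathcal O=0$ for $i>0$. As $V$ is affine,
$$H^d(W_V,\mathcal O)=H^d(Y',\mathcal A),\qquad\text{where }\mathcal A=(p|_{P_V})_*\mathcal O.\tag{1}$$

**Step 2: differentiate along the rulings.** The generic fibre of $P_V\to Y'$ is an open subset of $\mathbb P^1_F$. It has nonconstant functions, so it is affine. It contains $x=0$, because this point maps to the generic point of $C'$.

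Local sections of $\mathcal A$ therefore have expansions $\sum a_kx^k\in F[[x]]$. Taking the linear term defines an $\mathcal O_{Y'}$-linear map
$$\partial:\mathcal A\longrightarrow Fx=L\otimes F.$$
It is nonzero, is independent of the choice of $x$, and kills $\mathcal O_{Y'}$. We claim that, for some integer $e$,
$$t^e\partial(\mathcal A)\subset\mu^*L(K_{Y'/Y})=\omega_{Y'}\otimes\mu^*N^{-1}.\tag{2}$$

Put $R_k=H^0(Y,\mathcal R_k)$. Since $f$ is an isomorphism at the generic point of $C'$, finitely many generators of the $\mathcal O(C)$-algebra $\mathcal O(V)$ can be written as $b_i/b_0$. Here $b_i\in\bigoplus R_k$, and the degree-zero part of $b_0$ is nonzero. After shrinking $C$, that part is a unit times $t^c$.

The degree-$k$ term of $b_i/b_0$ lies in $t^{-c(k+1)}R_k$. Its degree-zero term is its restriction to $C'$, which is regular. With $e=2c$ we obtain
$$\mathcal O(V)\subset\prod_{k\ge0}t^{-ek}R_k.\tag{3}$$

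Let $D$ be a prime divisor on $Y'$, with valuation $v$ and uniformizer $\varpi$. Choose generators $x,y$ of $L,M$ at the generic point of $\mu(D)$. There $\mathcal R_k$ is generated by $\beta^{-\lfloor k/2\rfloor}x^k$. Put
$$\gamma=e\,v(t)+\tfrac12v(\beta),\qquad \Lambda=\Big\{\sum a_kx^k\in F[[x]]:v(a_k)\ge-k\gamma\text{ for all }k\Big\}.$$

The ring $\Lambda$ is normal, since it is the ring of invariants of an involution on $\mathcal O_{Y',D}[\varpi^{1/2}][[x/\varpi^\gamma]]$. Its fraction field contains $F(x)$. It contains $\mathcal O_{Y',D}$ and, by (3), $\mathcal O(V)$. Since $g$ is proper, the stalk $\mathcal A_D\subset F(x)$ is integral over the ring that these two generate. Hence $\mathcal A_D\subset\Lambda$.

The linear coefficient of an element of $\mathcal A_D$ thus satisfies
$$v(a_1)\ge-e\,v(t)-\lfloor v(\beta)/2\rfloor.$$
The pair $(Y,\frac12B)$ is klt, so $v(K_{Y'/Y})\ge\lfloor v(\beta)/2\rfloor$. This proves (2).

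**Step 3: apply duality.** Replace $e$ by the smallest integer for which (2) holds. Then
$$\varphi=t^e\partial:\mathcal A\to\omega_{Y'}\otimes\mu^*N^{-1}$$
is nonzero modulo $t$.

Let $\Gamma=\{t^2=0\}\subset Y'$. This is a proper Gorenstein scheme of dimension $d$, with $\omega_\Gamma\cong\omega_{Y'}|_\Gamma$. By (ii), $\mu^*N|_\Gamma$ is globally generated. Multiplying $\varphi|_\Gamma$ by a suitable global section gives a map
$$\psi:\mathcal A/t^2\mathcal A\to\omega_\Gamma\qquad\text{with }t\psi\ne0.$$

Serre duality gives $\operatorname{Hom}(\mathcal F,\omega_\Gamma)=H^d(\Gamma,\mathcal F)^\vee$ for coherent $\mathcal F$. By passage to limits, the same holds for quasi-coherent $\mathcal F$. Moreover, $H^d(\mathcal A)\to H^d(\mathcal A/t^2\mathcal A)$ is surjective, because $Y'$ is proper over the affine curve $C$ with $d$-dimensional fibres.

Thus $\psi$ defines a linear functional on $H^d(\mathcal A)$ that is nonzero on $tH^d(\mathcal A)$. It kills the image of $H^d(Y,\mathcal O)$, since $\partial$ kills $\mathcal O_{Y'}$. The proposition follows from (1). ∎

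In particular $H^d(W_V,\mathcal O)\ne0$, so $X'$ does not have rational singularities. For $n\ge4$ this already disproves the conjecture.

### 2.3. No Du Bois compactification

Suppose that $\bar U\supset U$ is a Du Bois compactification, and let $X'$ be its normalization. In the closure of the graph of $X'\dashrightarrow\bar X$, every point over $X'\setminus U$ maps to the finite set $\Phi$. The graph is therefore finite and birational over $X'$. So we obtain a morphism $f:X'\to\bar X$ as in §2.2.

Blowing up the singular locus of $T$ gives a resolution of $\bar X$. Its exceptional divisor consists of $\bar Y$ and a $\mathbb P^1$-bundle over $B$, meeting along a section of that bundle. Choose a resolution $\pi:W\to X'$ that dominates this one, agrees with it over $U$, and makes
$$E=(f\pi)^{-1}(\bar C)_{\rm red}$$
an snc divisor.

Let $E_1,E_2$ be the strict transforms of the two divisors just described. After blowing up any components of $E_1\cap E_2$ lying over $\Phi$, we may assume that $E_1\cap E_2$ is irreducible.

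Now restrict to $W_V=\pi^{-1}(V)$. Both $E_2$ and $E_1\cap E_2$ have the same $\mathcal O$-cohomology as $B\cap Y$, by pullback. Likewise $E_1$ has that of $Y$. By Mayer–Vietoris,
$$H^d(Y,\mathcal O)\xrightarrow{\ \sim\ }H^d(E_1\cup E_2,\mathcal O).$$
Hence $H^d(W_V,\mathcal O(-E_1-E_2))$ surjects onto the cokernel in Proposition 2.1.

All other components of $E$ in $W_V$ lie over $t=0$. So $t\,\mathcal O(-E_1-E_2)\subset\mathcal O(-E)$.

Apply (T1b) to $W\to\bar U$. Since $X'\to\bar U$ is finite, it shows that $R^d\pi_*\mathcal O(-E)\to R^d\pi_*\mathcal O$ is zero. Therefore $t$ annihilates the cokernel, contradicting Proposition 2.1. This proves Theorem A. ∎

## 3. Combinatorial lemmas

The rest of the paper proves Theorem B. Its notation is independent of §2.

For a finite list $\alpha=(\alpha_s)$ of real numbers, put
$$f_\alpha(k)=\sum_s\lfloor k\alpha_s\rfloor\qquad(k=0,1,2,\dots).$$
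This function is superadditive, and depends only on the sum and the fractional parts of the entries. Call $\alpha$ **good** if $f_\alpha(k)\ge-1$ for all $k$. A good list has nonnegative sum and stays good when entries are increased.

Let $g$ be an integer-valued superadditive function with $g(0)=0$ and finite slope
$$\sigma=\lim g(k)/k=\sup g(k)/k.$$
Call $g$ **deficient** if $g(k)+1\le k\sigma$ for some $k\ge1$. In that case $(g(k)+1)/k$ attains its infimum over $k\ge1$, since it tends to $\sigma$.

If $\alpha$ has two non-integer entries $\alpha_1,\alpha_2$, then $f_\alpha$ is deficient. Indeed, $k\sigma-f_\alpha(k)=\sum\{k\alpha_s\}$. If $\{\alpha_1\}+\{\alpha_2\}\ge1$, take $k=1$. Otherwise choose $k\ge1$ such that $(k+1)\alpha_1$ and $(k+1)\alpha_2$ are very close to integers. Then $\{k\alpha_1\}+\{k\alpha_2\}>1$.

We write $i\sim j$ for adjacent vertices of a tree.

**Lemma 3.1.** *Attach a list $\alpha_i$ to each vertex of a finite tree. Suppose that the concatenation of the lists is good. Suppose also that, at every vertex, the valence plus the number of non-integer entries is at least three. Then there are real numbers $x_{ij}$, for $i\sim j$, with*
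$$x_{ij}+x_{ji}>0,$$
*such that every list $(\alpha_i,(-x_{ij})_{j\sim i})$ is good.*

*Proof.* There is nothing to prove for one vertex. Otherwise let $i$ be a leaf with neighbour $j$. Let $f=f_{\alpha_i}$, and let $f'$ be the function of all the remaining entries. Both are deficient, and $f+f'\ge-1$. We claim that
$$Q(k,l):=l(f(k)+1)+k(f'(l)+1)>0\qquad(k,l\ge1).$$
This is clear if $k=l$. If $k>l$, then
$$f(k-l)\le f(k)-f(l)\le f(k)+f'(l)+1,$$
so $Q(k-l,l)\le Q(k,l)$. The case $l>k$ is symmetric. The claim follows by induction on $k+l$.

Thus $x_{ij}=\min(f(k)+1)/k$ and $x_{ji}=\min(f'(l)+1)/l$ have positive sum. Appending their negatives to the respective sides gives two good lists. Decrease $x_{ji}$ slightly so that it is not an integer. Delete $i$, append $-x_{ji}$ to $\alpha_j$, and use induction. ∎

Now consider a rational surface singularity whose minimal resolution graph is not a chain. Put $b_i=-E_i^2$. The **core** is the smallest subtree containing all vertices of valence at least three. Its complement consists of chains, called **legs**.

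Read a leg outward from the core, with self-intersections $-c_1,\dots,-c_r$. Its **weight** is $-1/[c_1,\dots,c_r]\in(-1,0)$, where the brackets denote the Hirzebruch–Jung continued fraction. For a core vertex $i$, let $\alpha_i$ be the list consisting of $b_i$ and the weights of the legs at $i$.

**Lemma 3.2.** *There are positive real numbers $x_{ij}$, for adjacent core vertices, with*
$$x_{ij}x_{ji}>1,$$
*such that every list $(\alpha_i,(-x_{ij})_{j\sim i})$ is good.*

*Proof.* For any tree with lists, write $f_i$ for the function at $i$. Define recursively
$$g_{ij}(k)=f_i(k)-\sum_{h\sim i,\ h\ne j}m_{ih}(k),\qquad m_{ji}(l)=\min\{k\ge0:g_{ij}(k)\ge l\}.$$
Both functions depend only on the side of the edge $ij$ containing $i$. When they are finite, the $g$'s are superadditive, the $m$'s are subadditive, and all vanish at zero.

Call the tree *admissible* if all the $m$'s are finite and every vertex satisfies
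$$\sum_{j\sim i}m_{ij}(k)\le f_i(k)+1\quad\text{for all }k.\tag{$R_i$}$$
For any neighbour $j$, this condition says that $m_{ij}\le g_{ij}+1$. Since $m_{ij}(1)\ge1$, it gives $g_{ij}(1)\ge0$. In an admissible tree all the $g$'s are therefore nondecreasing, and
$$g_{ji}(g_{ij}(k)+1)\ge k.\tag{4}$$

**(a) The full resolution graph, with lists $(b_i)$, is admissible.** Repeat Laufer's sequence indefinitely. The fundamental cycle is anti-nef and has full support. So every step still satisfies $Z\cdot E_i\le1$, and all coefficients tend to infinity.

Let $c_{ij}(k)$ be the coefficient of $E_j$ at the step that raises the coefficient of $E_i$ from $k$ to $k+1$. Then
$$\sum_{j\sim i}c_{ij}(k)\le kb_i+1,\qquad c_{ji}(c_{ij}(k))\ge k+1.$$
We show $m_{ij}\le c_{ij}$ by induction on the size of the side containing $j$. For $l=c_{ij}(k)$, the inductive hypothesis gives $g_{ji}(l)\ge c_{ji}(l)-1\ge k$, as required. Admissibility follows.

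**(b) Cutting a leaf.** Let $i$ be a leaf of an admissible tree, with neighbour $j$. Suppose that $ly\le g_{ji}(l)+1$ for all $l$. Delete $i$ and append $-y$ to the list at $j$. We claim that the new tree is admissible.

Condition $(R_j)$ holds by the choice of $y$. Proceed outward from $j$. Suppose that $(R_u)$ holds, and let $w$ be a neighbour of $u$ farther from $j$. The function $g_{wu}$ is unchanged, hence nondecreasing. Given $l$, put $k=g_{wu}(l)+1$. Then $m_{uw}(k)>l$, so $(R_u)$ gives $g_{uw}(k)\ge l$. Hence $m_{wu}(l)\le k$, which is $(R_w)$. This proves the claim.

If the list at $i$ has sum $\sigma$ and at most one non-integer entry, then $m_{ji}(l)=\lceil l/\sigma\rceil$. So $y=1/\sigma$ is allowed. Cutting off the legs in this way shows that the core, with its lists $\alpha_i$, is admissible.

**(c) A strict inequality.** For an edge of an admissible tree, put $a=g_{ij}+1$ and $a'=g_{ji}+1$. We claim that
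$$a(k)a'(l)>kl\qquad(k,l\ge0).\tag{5}$$
Take a counterexample with $k+l$ minimal. Since $a,a'\ge1$, either $l\ge a(k)$ or $k\ge a'(l)$. By symmetry assume the first. Superadditivity and (4) give $a'(l-a(k))\le a'(l)-k$. Thus
$$a(k)\,a'(l-a(k))\le k\,(l-a(k)),$$
which is a smaller counterexample.

**(d) Deficiency propagates.** In an admissible tree, let $\sigma_{ij}>0$ be the slope of $g_{ij}$. We have $m_{ji}(l)\ge l/\sigma_{ij}$ and $m_{ji}(l)/l\to1/\sigma_{ij}$. Consequently,
$$k\sigma_{ij}-g_{ij}(k)=\sum_s\{k\alpha_{i,s}\}+\sum_{h\sim i,\ h\ne j}\Big(m_{ih}(k)-\frac{k}{\sigma_{hi}}\Big),$$
and all terms on the right are nonnegative.

Suppose that $g_{hi}(q)+1\le q\sigma_{hi}$. For $k=g_{hi}(q)+1$ we get $m_{ih}(k)\ge q+1\ge k/\sigma_{hi}+1$. So $g_{ij}$ is deficient for each neighbour $j\ne h$. It follows that $g_{ij}$ is deficient whenever the side containing $i$ has a vertex with two non-integer entries.

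**(e) Cutting down the core.** If the core has one vertex, we are done by (b). Otherwise each of its leaves has at least two legs. Fix one leaf $r$. We successively cut leaves $i\ne r$, always appending an irrational entry $-x_{ji}$ at the neighbour $j$.

Suppose first that the current list at $i$ has at least two non-integer entries. Both $g_{ij}$ and $g_{ji}$ are deficient by (d). By (5),
$$x_{ij}:=\min_{k\ge1}a(k)/k\qquad\text{and}\qquad y_+:=\min_{l\ge1}a'(l)/l$$
have product greater than one. Cut using an irrational $x_{ji}\in(1/x_{ij},y_+)$. The list at $i$ with $-x_{ij}$ appended is good.

Otherwise $i$ was not a leaf of the core. Its only non-integer entry is then an irrational $-x_{ih}$ from an earlier cut. Let $\sigma$ be the sum of its list, and cut with $x_{ji}=1/\sigma$. Now decrease $x_{ih}$ by a small $\epsilon>0$, keeping $x_{ih}x_{hi}>1$, and put $x_{ij}=\sigma+\epsilon$. The final list at $i$ has sum zero and at most two non-integer entries, so it is good.

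When only $r$ remains, $(R_r)$ says that its list is good. ∎

The next lemma takes care of monodromy.

**Lemma 3.3.** *Let a finite group act on a finite tree. Consider unknowns $y_{ij}=-y_{ji}$ in a totally ordered abelian group. At each vertex $i$, impose a condition on $(y_{ij})_{j\sim i}$ that is preserved when these values decrease. Suppose that the group permutes the conditions. If there is a solution, then there is an invariant solution.*

*Proof.* The group fixes a vertex or inverts an edge. On edges oriented away from that vertex or edge, replace $y_{ij}$ by $\min_g y_{gi,gj}$. On the inverted edge, if there is one, put $y=0$.

For each vertex $i$, the new values at $i$ are at most the old values at a suitable translate $gi$. At the fixed vertex take $g=1$. At an end of the inverted edge, choose $g$ so that the old value on that edge is nonnegative. At any other vertex, choose $g$ attaining the minimum on the incoming edge. ∎

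## 4. Du Bois cones over trees of lines

Let $E$ be a nodal tree of projective lines over a field of characteristic zero, with rational nodes. For each component $F$, choose an integer $n_F\ge1$ and a ℚ-divisor $D_F$ supported on rational points. Put
$$\mathcal G_F=\bigoplus_{k\ge0}\mathcal O_F(\lfloor kD_F\rfloor),$$
with the $k$-th summand in degree $kn_F$.

Near a point with local coordinate $u$ and coefficient $\alpha$, the space $\operatorname{Spec}\mathcal G_F$ is the toric surface with monomials
$$u^j\xi^k,\qquad k\ge0,\quad j+k\alpha\ge0.$$
Its reduced fibre over the point is the affine line with monomials $j+k\alpha=0$.

Suppose that at each node the two lines are identified by a graded isomorphism. The subalgebra $\mathcal G\subset\prod_F\mathcal G_F$ of sections that agree on these lines is a **cone algebra**. Call it **good** if every $D_F$ has positive degree and its list of coefficients remains good after the coefficients at the nodes are slightly decreased. If $F$ contains a node, the second condition implies the first.

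**Lemma 4.1.** *A good cone algebra satisfies $H^1(E,\mathcal G)=0$. Over ℂ, the surface $\operatorname{Spec}H^0(E,\mathcal G)$ is Du Bois. Outside its vertex it has only smooth points and double normal crossings.*

*Proof.* We have $\mathcal G_0=\mathcal O_E$. Let $N_F$ be the sum of the nodes on $F$. For $d>0$, the sheaf $\mathcal G_d$ contains
$$\bigoplus_{n_F\mid d}\mathcal O_F\Big(\Big\lfloor\frac d{n_F}(D_F-\epsilon N_F)\Big\rfloor\Big)$$
with quotient of finite length. For small $\epsilon>0$, every summand has degree at least $-1$. This proves the vanishing.

Locally, $\operatorname{Spec}\mathcal G$ is a toric surface or two toric surfaces glued along a line. It is Du Bois by (T1a). Outside the zero section $E$ it has only smooth points and double normal crossings.

The algebra $\mathcal G$ is finite over a Veronese subalgebra that is the symmetric algebra of an ample line bundle. Hence $\operatorname{Spec}\mathcal G\to\operatorname{Spec}H^0(\mathcal G)$ is proper, contracts $E$ to the vertex, and is an isomorphism elsewhere. Now apply (T1a), using $H^1(\mathcal G_{>0})=0$. ∎

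## 5. Proof of Theorem B

### 5.1. The local construction

**Proposition 5.1.** *Let $\operatorname{Spec}A$ be an affine threefold and $C\subset\operatorname{Spec}A$ a smooth closed curve. Let $t\in A$ have exactly one zero $x$ on $C$, and suppose that this zero is simple. Assume that $\operatorname{Spec}A[1/t]$ has rational singularities and that its non-klt locus is $C\setminus\{x\}$.*

*Then there is a finitely generated algebra*
$$A[\mathfrak m_x/t]\subset A'\subset A[1/t]$$
*with rational singularities such that $C$ lifts to $\operatorname{Spec}A'$. Only finitely many non-klt points of $\operatorname{Spec}A'$ lie outside the lifted curve.*

*Proof.* Put $R=\mathbb C[[s]]$ with $s^e=t$. Let $K$ be its fraction field and let $G=\operatorname{Gal}(K/\mathbb C((t)))$. We will replace $e$ by a multiple finitely many times.

Set $A_K=A\otimes_{\mathbb C[t]}K$. The curve $C$ defines a $K$-point $p$ of the normal surface $\operatorname{Spec}A_K$. This point is a rational singularity that is not klt, so its resolution graph is not a chain. Choose $e$ so that the exceptional curves are copies of $\mathbb P^1_K$ meeting at $K$-points.

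**Step 1: degenerate the surface to a cone.** By Lemma 3.2 there are positive rational numbers $z_i$, indexed by the core, with $z_j/z_i<x_{ij}$. The lists
$$(\alpha_i,(-z_j/z_i)_{j\sim i})\tag{6}$$
remain good when their last entries are slightly decreased. By Lemma 3.3, applied to the ratios in $\mathbb Q_{>0}$, we can arrange this with the $z_i$ invariant under $G$. Rescale so that $z_i=1/n_i$ with $n_i$ positive integers.

Let $S\to\operatorname{Spec}A_K$ be obtained from the minimal resolution of $p$ by contracting the legs. Its exceptional curve $E=\bigcup E_i$ is the core. Put
$$Z=\sum z_iE_i,\qquad J_d=\mathcal O_S(-\lceil dZ\rceil),\qquad\mathcal G_K=\bigoplus_{d\ge0}J_d/J_{d+1}.$$

This is a cone algebra with $n_{E_i}=n_i$. Its divisors $D_i$ represent $-n_iZ|_{E_i}$ and have the fractional parts and sums of the lists (6). This can be checked in local toric coordinates:

- At a node, the monomial with orders $(k,l)$ along $(E_i,E_j)$ has degree $\min(n_ik,n_jl)$. The associated graded algebra glues the two cones on which this function is linear. The cone belonging to $E_i$ is $l-kz_j/z_i\ge0$.
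- At a contracted leg, let $l$ be the order along the first curve of the leg. The cone is $l-k/[c_1,\dots,c_r]\ge0$.

The degrees of the $D_i$ are positive. For a one-vertex core this follows from negative definiteness, and otherwise from the choice of the $z_i$. Thus $\mathcal G_K$ is good and $-Z$ is relatively ample.

Serre vanishing gives $H^1(J_d)=0$ for large divisible $d$. Lemma 4.1 and descending induction give this for every $d$. With $F^d=H^0(J_d)\subset A_K$, we obtain
$$\operatorname{gr}_FA_K=B_K:=H^0(E,\mathcal G_K).$$
The filtration is $G$-invariant. Its Rees algebra is finitely generated, so the filtration is cofinal with the powers of $F^1=\mathfrak m_p$.

**Step 2: extend the cone over $R$.** Mark the nodes and the contracted legs on $E_i$. After a linear equivalence, $D_i$ is supported on the marks.

If there are at least three marks, let $\mathcal E_i/R$ be the stable model of the marked curve. Otherwise there are exactly two, and we take a smooth model in which they remain distinct. These smooth models can be chosen compatibly with $G$. Indeed, allowing base change, the choices form an affine line over ℚ, on which the finite stabilizer has a fixed point.

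Extend $D_i$ to $\mathcal E_i$ by taking its closure and adding a vertical ℚ-divisor $V_i$. Call the result $\bar D_i$. After base change we may assume that $V_i$ is integral.

We compute the special fibre of $\bigoplus_k\mathcal O(\lfloor k\bar D_i\rfloor)$. Away from the nodes of the special fibre, this algebra is locally a constant family of toric surfaces. At a node $uv=s^m$, write $V_i=aF+bF'$, where $u$ is a coordinate on $F$. The $k$-th summand has the monomial basis
$$s^{\max(-ka,\,-kb-mj)}u^j\qquad(j\in\mathbb Z).$$
Modulo $s$, we get two toric surfaces glued along a line.

The special fibre is therefore a cone algebra. The divisor $D_F$ has the coefficients of $D_i$ at the marks on $F$, and coefficient
$$w_{FF'}=(b-a)/m$$
at the node with $F'$. Since the dual graph is a tree, any antisymmetric rational numbers $w_{FF'}$ can be realized. They determine $V_i$ up to a multiple of the fibre.

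Decrease the coefficients of $D_i$ at the nodes of $E$ slightly, making them non-integers and keeping the list good. The coefficients at the legs are already non-integers. For a stable model, apply Lemma 3.1 to its dual tree, and choose antisymmetric rational numbers $w_{FF'}>-x_{FF'}$. For a two-marked model there is nothing to choose. Every $D_F$ now satisfies the goodness condition of §4, where both the old and the new nodes count as nodes.

We can also make the degrees $\deg D_F$ invariant under $G$. Apply Lemma 3.3 to the stabilizer of one $E_i$ in each orbit, with unknowns
$$y_{FF'}=(\text{total degree on the side containing }F')-\tfrac12\deg D_i,$$
and transport the result along the orbit. Decreasing $y_{FF'}$ increases $w_{FF'}$, so the conditions are monotone. They depend only on degrees and fractional parts, so the stabilizer permutes them.

At a node of $E$, the two algebras over $R$ determine two subrings $R[s^c\zeta]$ and $R[s^{c'}\zeta]$ of the coordinate ring $K[\zeta]$ of the common line. Since $E$ is a tree, we can add rational multiples of the fibre to the $V_i$ so that these agree at every node. After a further base change all the $V_i$ are integral.

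Glue along these lines to obtain a graded algebra $\mathcal G$ extending $\mathcal G_K$. The restriction maps to the lines are surjective, and the lines are flat over $R$. So gluing commutes with reduction modulo $s$, and $\mathcal G/s\mathcal G$ is a good cone algebra.

By Lemma 4.1 and Nakayama's lemma, $B=H^0(\mathcal G)$ is a finitely generated graded $R$-algebra with
$$B[1/s]=B_K,\qquad B/sB=H^0(\mathcal G/s\mathcal G).$$

The degrees $\deg D_F$ determine $\mathcal G$ up to a common rescaling $\mathcal G_d\mapsto s^{cd}\mathcal G_d$, with $c\in\mathbb Q$. Each element of $G$ therefore sends $\mathcal G$ to such a rescaling. Since $G$ is finite, $c=0$. Thus $B$ is $G$-stable.

**Step 3: realize $B/sB$ as a special fibre.** Choose a finite $G$-stable collection of pairs $(x_j,d_j)$, with $d_j\ge1$ and $x_j\in F^{d_j}$, whose classes in $B_K$ lie in $B$ and generate it over $R$.

Also choose finitely many generators $y$ of the $\mathbb C[[t]]$-algebra $A\otimes_{\mathbb C[t]}\mathbb C[[t]]$ that vanish at $p$. Add the pairs $(t^cy,1)$ to the collection, with $c$ large enough that their classes lie in $B$. For $N\gg0$, put
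$$x_j'=x_j/t^{Nd_j},\qquad A_N=R[x_j']\subset A_K.$$
This algebra is $G$-stable, contains $A[\mathfrak m_x/t]$, and satisfies $A_N[1/s]=A_K$. We claim that
$$A_N/sA_N\cong B/sB.\tag{7}$$

Give the variable $X_j$ weight $d_j$. Under $K[X]\to A_K$, $X_j\mapsto x_j$, the span of the monomials of weight at least $d$ maps onto $F^d$. Indeed, it does so modulo every $F^{d'}$, and its image contains $\mathfrak m_p^d$.

Let $P_a$ be finitely many homogeneous generators of the kernel of $R[X]\to B$. By the preceding paragraph, each lifts to a relation $(P_a+Q_a)(x)=0$, where all terms of $Q_a\in K[X]$ have higher weight than $P_a$. For $N\gg0$, rescaling gives relations
$$(P_a+sQ_a')(x')=0\qquad\text{with }Q'_a\in R[X].$$

Conversely, let $H\in R[X]$ be any relation among the $x_j'$. Its part of lowest weight lies in $(P_a)$. Subtracting multiples of the displayed relations repeatedly shows that, for every $d$,
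$$H\in(P_a+sQ_a')+(\text{terms of weight}\ge d).$$
Hence $H$ modulo $s$ lies in the homogeneous ideal generated by the $P_a$ modulo $s$. This proves (7).

**Step 4: descend.** Write $A[s]$ for $A[s]/(s^e-t)$. By truncating power series, we can choose generators of $A_N$ over $A\otimes_{\mathbb C[t]}R$ that lie in $A[s][1/s]$. Let $\widetilde A$ be the $A[s]$-algebra generated by these elements and their conjugates. By flatness, $\widetilde A\otimes_{\mathbb C[s]}R=A_N$.

Thus $\widetilde A/s\widetilde A\cong B/sB$ is Du Bois by Lemma 4.1. The algebra $\widetilde A[1/s]$ is étale over $A[1/t]$, so it has rational singularities. By (T3), $\widetilde A$ has rational singularities. Hence so does
$$A'=\widetilde A^G.$$

All the $x_j'$ vanish at $p$. Therefore $C$ lifts to $\operatorname{Spec}A'$, with $x$ going to the image of the vertex.

Along $s=0$ and away from the vertex, $\operatorname{Spec}\widetilde A$ is Gorenstein by Lemma 4.1. Being rational, it is canonical there. Outside the lifted curve, $\operatorname{Spec}A'$ is thus locally a finite quotient of a klt variety. It is therefore klt in codimension two there, which proves the last assertion. ∎

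### 5.2. The global construction

In dimension at most two, normalize and resolve the isolated singular points outside $U$.

Let $\dim X=3$, and let $\Sigma$ be the closure of the non-klt locus of $U$. It has dimension at most one. By blowing up outside $U$, we may assume that $X\setminus U$ supports a Cartier divisor and that $\Sigma$ is smooth at the finitely many points of $\Sigma\setminus U$.

At such a point $x$, choose a local function $t$ that restricts to a parameter on $\Sigma$. A local equation of the boundary has the form $ut^m+\eta$, where $u$ is a unit and $\eta\in I_\Sigma$. Blow up $x$ and the successive points above it on the strict transform of $\Sigma$, a total of $m+1$ times. The equation becomes $t^m$ times a unit. We may therefore assume that Proposition 5.1 applies to an affine neighbourhood $\operatorname{Spec}A$ of each point $x\in\Sigma\setminus U$.

The scheme $\operatorname{Spec}A[\mathfrak m_x/t]$ is a chart of $\operatorname{Bl}_xX$, on which $t$ defines the exceptional divisor. In turn, $\operatorname{Spec}A'$ is a chart of the blow-up of an ideal containing a power of $t$. Extend the centre of this second blow-up to $\operatorname{Bl}_xX$ by taking its scheme-theoretic closure. We obtain a modification of $X$ that is an isomorphism outside $x$ and contains $\operatorname{Spec}A'$ as an open subset.

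Do this for every $x\in\Sigma\setminus U$, and normalize. The resulting variety $X_1$ has rational singularities along the strict transform $\Sigma_1$ of $\Sigma$. By the last assertion of Proposition 5.1, $\Sigma_1$ has an open neighbourhood $\Omega$ such that $\Omega\setminus\Sigma_1$ is klt.

Apply (T5) to $X_1\setminus\Sigma_1$. The resulting modification is an isomorphism over both $\Omega\setminus\Sigma_1$ and $U\setminus\Sigma_1$. It therefore glues to the identity of $\Omega$. This gives a proper birational morphism $X'\to X$ that is an isomorphism over $U$, where $X'$ has rational singularities. Theorem B is proved. ∎
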